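\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Riem}{\mathrm{Rm}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\scal}{\mathrm{scal}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Leb}{Leb}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

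\begin{document}
\title[Generic instability of Hermitian symmetric spaces]{Compact Hermitian symmetric spaces and the generic instability of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hall, Murphy and Waldron proved that the K\"ahler--Einstein metric on the Grassmannian $Gr_{p}(\mathbb{C}^{N})$ is dynamically unstable under the Ricci flow if $N\neq 2p$. We prove a stronger form of instability, and do so for every compact Hermitian symmetric space except $\mathbb{CP}^{1}$: the initial metrics whose rescaled Ricci flow converges to the K\"ahler--Einstein metric form a nowhere dense set. In particular, a generic Ricci flow on $\mathbb{CP}^{2}$ does not converge to the Fubini--Study metric. Most of the irreducible spaces have no linearly unstable direction, and the proof uses a new criterion involving the third and fourth variations of Perelman's entropy. The criterion also determines exactly which simply connected compact symmetric spaces attract an open set of metrics.
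\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}
The Fubini--Study metric on $\mathbb{CP}^{N}$ attracts every K\"ahler--Ricci flow in its K\"ahler class \cite{TZ}, and the second variation of Perelman's entropy $\nu$ there is non-positive \cite{CHI}. Kr\"oncke \cite{Kr1} discovered that for $N>1$ it is nevertheless dynamically unstable, meaning that a non-trivial ancient Ricci flow emerges from it (see also Knopf and Sesum \cite{KS}). The instability is detected by the third variation of $\nu$ in a conformal direction. Hall, Murphy and Waldron \cite{HMW} evaluated this variation on all the compact irreducible Hermitian symmetric spaces. They deduced that $Gr_{p}(\mathbb{C}^{N})$ is dynamically unstable when $N\neq 2p$, and found that the variation vanishes on all the other spaces.

Several further results are now available. Hall \cite{Hall} proved that the group $G_{2}$ is dynamically unstable. Along infinitesimal Einstein deformations, the third variation of $\nu$ is Koiso's obstruction polynomial \cite{BHMW}. This polynomial is non-zero on the Grassmannians of rank at least two, by Schwahn and Semmelmann \cite{SS}, and on $SU(N)/SO(N)$, by Hall, Schwahn and Semmelmann \cite{HSS}. So these spaces, which include $Gr_{p}(\mathbb{C}^{2p})$ for $p>1$, are dynamically unstable too. For projective spaces, Li and Zhang \cite{LZ} used the next order in the expansion to prove rigidity, and the flows leaving the Fubini--Study metric are studied in \cite{GIKW} and \cite{Li}.

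Dynamical instability says that \emph{some} flow leaves the Einstein metric. In the study of generic singularities (see for example \cite{KO}) one needs to know whether \emph{every} flow converging to the metric can be diverted by a small change of its initial value. At a degenerate critical point these are different questions. The origin is unstable for the gradient flow of $x^{3}$ and still attracts a half-line; see \cite{Sz} for higher dimensions.

Let $g$ be an Einstein metric of positive scalar curvature on a closed manifold $M$. The \emph{basin} $\cB(g)$ is the set of smooth metrics $g_{0}$ on $M$ whose Ricci flow $g_{0}(t)$ satisfies
$$c_{i}\,\phi_{i}^{\ast}g_{0}(t_{i})\rightarrow g \quad\textrm{in } C^{\infty}$$
for some constants $c_{i}>0$, diffeomorphisms $\phi_{i}$, and times $t_{i}$ increasing to the maximal time of existence. The metric $g_{0}$ need not be close to $g$. We give the space of metrics the $C^{\infty}$ topology.

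\begin{definition}
The metric $g$ is \emph{generically unstable} if there are $\epsilon_{0}>0$ and an open set $\cO$ of metrics such that $\cB(g)\subset\overline{\cO}$ and every Ricci flow starting in $\cO$ reaches a metric with $\nu>\nu(g)+\epsilon_{0}$.
\end{definition}

As $\nu$ is monotone along the flow, $\cO$ is then disjoint from $\cB(g)$. Thus $\cB(g)$ lies in the boundary of an open set and is nowhere dense. A generically unstable metric cannot be dynamically stable, so it is dynamically unstable by Kr\"oncke's dichotomy \cite{Kr2}. Our main result therefore strengthens the conclusion of \cite[Theorem 1.2]{HMW} and extends it to the largest possible class of Hermitian symmetric spaces.

\begin{theorem}\label{ThmH}
Let $(M,g)$ be a Hermitian symmetric space of compact type, other than $\mathbb{CP}^{1}$, with its K\"ahler--Einstein metric. Then $g$ is generically unstable. In particular, the Ricci flow starting from any metric in an open dense set does not converge to $g$, even along a sequence of times and up to scaling and diffeomorphisms.
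\end{theorem}

To our knowledge this is new even for $\mathbb{CP}^{2}$. Together with Cao and He's classification of linear stability \cite{CH}, the method gives a complete answer for simply connected symmetric spaces.

\begin{theorem}\label{ThmS}
Let $(M,g)$ be a simply connected compact symmetric space with $g$ Einstein. Then $\cB(g)$ contains a neighbourhood of $g$ if $M$ is one of the following:
\begin{enumerate}
\item a round sphere,
\item one of the groups $Spin(N)$ with $N\geq 7$, $E_{6}$, $E_{7}$, $E_{8}$, $F_{4}$,
\item $SO(p+q)/(SO(p)\times SO(q))$ with $p\geq q\geq 3$ and $p+q\geq 7$,
\item a space of type $\mathrm{EI}$, $\mathrm{EII}$, $\mathrm{EV}$, $\mathrm{EVI}$, $\mathrm{EVIII}$, $\mathrm{EIX}$, $\mathrm{FI}$ or $\mathrm{G}$.
\end{enumerate}
In every other case $g$ is generically unstable.
\end{theorem}

Both theorems follow from a criterion for general Einstein metrics, Theorem \ref{ThmC}. Its scheme, in which a perturbation of the initial data is carried to the fixed point and there changes the entropy, was used by Sun and Xue \cite{SX} for linearly unstable closed shrinkers of mean curvature flow. In the absence of an unstable eigenvalue, we study instead how the flow distorts volume on a centre manifold. Symmetry forces the cubic term of $\nu$ to be a harmonic polynomial, so that the flow almost preserves volume. When the cubic term vanishes, we show that the quartic term is subharmonic, so that the flow expands volume. Avoidance of degenerate saddles in finite dimensions has also been studied, by blowing up the critical point, in \cite{AHW}; our argument needs no description of the critical points on the blow-up.

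\section{Background}\label{sec:2}
Throughout, $(M^{n},g)$ is closed and connected with $\Ric(g)=g$. An integral $\int$ with no measure indicated is a mean value with respect to $dV_{g}$, and $(\cdot,\cdot)$, $\|\cdot\|_{2}$ are the corresponding $L^{2}$ product and norm. We write $\Delta=\tr\nabla^{2}$. The letter $A$ denotes a constant that may change from line to line.

\subsection{Stability}
Perelman's entropy \cite{Per} of a metric $\gamma$ is the infimum $\nu(\gamma)$ of
$$\mathcal{W}(\gamma,f,\tau)=\int_{M}\left[\tau(\scal_{\gamma}+|\nabla f|^{2})+f-n\right]d\mu,\qquad d\mu=(4\pi\tau)^{-n/2}e^{-f}dV_{\gamma},$$
over all $f$ and $\tau>0$ for which $d\mu$ is a probability measure. It is invariant under scaling and diffeomorphisms, and non-decreasing along the Ricci flow.

We use the following facts from \cite{Kr2}. For $\gamma$ close to $g$ in $C^{2,\alpha}$, the minimiser $(f,\tau)$ is unique and is given by the analytic implicit function theorem. It therefore depends analytically on $\gamma$, in $C^{2,\alpha}$ and in the higher H\"older norms, and so does $\nu$. At $g$ the function $f$ is constant and $\tau=1/2$. If we set
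$$\cG(\gamma)=-2(\Ric(\gamma)+\nabla^{2}f)+\frac{\gamma}{\tau},\qquad (h,k)_{\gamma}=2\tau\int_{M}\langle h,k\rangle_{\gamma}\,d\mu,$$
then the first variation formula and the {\L}ojasiewicz--Simon inequality read
\begin{equation}\label{LS}
4D\nu(\gamma)k=(\cG(\gamma),k)_{\gamma},\qquad |\nu(\gamma)-\nu(g)|^{\sigma}\leq A\|\cG(\gamma)\|_{2},
\end{equation}
for some $\sigma\in[1/2,1)$.

Let $\cH$ be the space of smooth symmetric $2$-tensors with $\dv h=0$ and $\int\tr h=0$. It is the orthogonal complement of the tensors $\cL_{X}g+cg$, and it is preserved by the operator
$$Lh=-\Delta h-2\Riem(h,\cdot).$$
Let $\cX$ and $\cY$ be the closures of $\cH$ in $C^{6,\alpha}$ and $C^{4,\alpha}$, and let $\|\cdot\|$ be the norm of $\cX$. We expand the entropy on $\cX$ into homogeneous terms,
$$F(h):=\nu(g+h)-\nu(g)=F_{2}(h)+F_{3}(h)+F_{4}(h)+\cdots.$$
Cao, Hamilton and Ilmanen \cite{CHI} showed that $F_{2}(h)=-\frac{1}{8}(Lh,h)$. We call $g$ \emph{linearly stable}, \emph{neutral}, or \emph{linearly unstable} according as the least eigenvalue of $L$ on $\cH$ is positive, zero, or negative. Let $K\subset\cH$ be the sum of the eigenspaces of $L$ with non-positive eigenvalue. It is a finite-dimensional Euclidean space with norm $|x|=\|x\|_{2}$, and we denote its Laplacian by $\Delta_{K}$.

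If $g$ is neutral then $K$ is the kernel of $L$, and we define the cubic form $C=F_{3}|_{K}$. If moreover $C=0$, we define
\begin{equation}\label{Qdef}
Q(x)=F_{4}(x)+\sup_{k\in\cX}\left[DF_{3}(x)k+F_{2}(k)\right],\qquad x\in K.
\end{equation}
Lemma \ref{redlem} will show that $Q$ is a quartic form. Both $C$ and $Q$ are invariant under the isometry group of $g$.

They can be computed from curves that do not lie in $g+\cX$. By the slice construction \cite{Ebin}, for $r$ large there is a $C^{5}$ map $\Pi$ from a $C^{r}$ neighbourhood of $g$ to $\cX$ such that $g+\Pi(\gamma)$ is a constant multiple of a pull-back of $\gamma$. (One solves $\dv_{g}((\exp X)^{\ast}\gamma)=0$ by the implicit function theorem, with $X$ orthogonal to the Killing fields, and then rescales.) We have $\Pi(g)=0$, and $D\Pi(g)$ is the orthogonal projection onto $\cX$.

\begin{lemma}\label{curvelem}
Suppose $g$ is neutral. Let $g_{s}$ be a smooth curve of metrics through $g$ at $s=0$, whose velocity there projects to $x\in K$. Then $\nu(g_{s})=\nu(g)+s^{3}C(x)+O(s^{4})$. If $C=0$, the coefficient of $s^{4}$ in $\nu(g_{s})$ is at most $Q(x)$.
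\end{lemma}
\begin{proof}
Write $\Pi(g_{s})=sx+s^{2}k+O(s^{3})$. Since $Lx=0$,
\[F(\Pi(g_{s}))=s^{3}C(x)+s^{4}\left[F_{4}(x)+DF_{3}(x)k+F_{2}(k)\right]+O(s^{5}).\qedhere\]
\end{proof}

\subsection{The neutral directions}
Let $E=\{u:\Delta u=-2u\}$. Let $\varepsilon(g)$ be the space of infinitesimal Einstein deformations, that is, of trace-free $k\in\cH$ with $Lk=0$. For $u\in E$ the projection of $2ug$ to $\cH$ is
$$h_{u}=2(ug+\nabla^{2}u),\qquad\textrm{and}\qquad \|h_{u}\|_{2}^{2}=4(n-2)\|u\|_{2}^{2}.$$
If $g$ is neutral, then the non-zero eigenvalues of $-\Delta$ on functions are at least $2$, and
\begin{equation}\label{kernel}
K=\{h_{u}:u\in E\}\oplus\varepsilon(g);
\end{equation}
see \cite{CHI} and \cite[Section 3]{CH}. If $g$ is K\"ahler, Matsushima's theorem \cite{Mat} identifies $E$ equivariantly with the Lie algebra $\mathfrak{g}$ of Killing fields. Einstein products are linearly unstable, as are K\"ahler--Einstein metrics with $h^{1,1}>1$ \cite{CHI}. For symmetric spaces we need two classifications.

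\begin{theorem}[Koiso \cite{Koi}; see also {\cite[Section 1]{SS}}]\label{Koiso}
A simply connected compact irreducible symmetric space has $\varepsilon(g)=0$ unless it is $SU(N)$, $SU(N)/SO(N)$ or $SU(2N)/Sp(N)$ with $N\geq 3$, $E_{6}/F_{4}$, or $Gr_{p}(\mathbb{C}^{p+q})$ with $p,q\geq 2$. In these cases $\varepsilon(g)\cong\mathfrak{g}$ as a $\mathfrak{g}$-module.
\end{theorem}

\begin{theorem}[Cao--He {\cite[Theorem 4.3]{CH}}]\label{CaoHe}
Among the simply connected compact irreducible symmetric spaces, the linearly stable ones are those listed in Theorem \ref{ThmS}. The neutral ones are $G_{2}$, $SU(N)/SO(N)$ with $N\geq3$, and the Hermitian symmetric spaces not isometric to any $Sp(N)/U(N)$, $N\geq 1$. The rest are linearly unstable.
\end{theorem}

\subsection{The Ricci flow on a slice}\label{slice}
Let $h\in\cX$ be small and put $\gamma=g+h$. There are a unique vector field $X$, orthogonal to the Killing fields of $g$, and a unique constant $c$ such that
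$$\cV(h):=\cG(\gamma)+\cL_{X}\gamma+c\gamma$$
lies in $\cY$. Indeed, this is a linear system for $(X,c)$ which depends smoothly on $h$ and is invertible at $h=0$. So $\cV$ is a smooth map from a neighbourhood of $0$ in $\cX$ to $\cY$. If
\begin{equation}\label{flow}
\frac{dh}{dt}=\cV(h),
\end{equation}
then $g+h(t)$ is the Ricci flow starting at $g+h(0)$, up to diffeomorphisms, scaling and an increasing change of time.

\begin{lemma}\label{gradlem}
For small $h$ and all $k\in\cX$ we have $\|\cG(g+h)\|_{2}\leq A\|\cV(h)\|_{2}$ and
\begin{equation}\label{grad}
4DF(h)k=(\cV(h),k)+O\left(\|h\|\,\|\cV(h)\|_{2}\,\|k\|_{2}\right).
\end{equation}
In particular $D\cV(0)=-L$.
\end{lemma}
\begin{proof}
Put $Z=\cL_{X}\gamma+c\gamma$ and $Z_{0}=\cL_{X}g+cg$. Korn's inequality $\|X\|_{H^{1}}+|c|\leq A\|Z_{0}\|_{2}$ gives $\|Z-Z_{0}\|_{2}\leq A\|h\|\|Z\|_{2}$. We have $(Z,\cG)_{\gamma}=0$ by the invariance of $\nu$, and $(Z_{0},\cV)=0$. The products $(\cdot,\cdot)_{\gamma}$ and $(\cdot,\cdot)$ differ by $O(\|h\|)$, so
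$$(Z,Z)_{\gamma}=(Z,\cV)_{\gamma}=O(\|h\|\,\|Z\|_{2}\,\|\cV\|_{2}).$$
Thus $\|\cV-\cG\|_{2}\leq A\|h\|\|\cV\|_{2}$, and the lemma follows from (\ref{LS}).
\end{proof}

The spaces $\cX$ and $\cY$ are little H\"older spaces, on which $-L$ generates an analytic semigroup with continuous maximal regularity. The theory of fully nonlinear parabolic equations (\cite{Ang}, \cite{DL}, \cite[Chapters 8 and 9]{Lun}) therefore applies to (\ref{flow}). Writing $P$ for the orthogonal projection onto $K$ and $P^{\perp}=1-P$, it gives the following.
\begin{enumerate}[(a)]
\item For each $T>0$, the time-$T$ map of (\ref{flow}) is defined and $C^{1}$ near $0\in\cX$, and its derivative at $0$ is $e^{-TL}$. The norm of $e^{-TL}$ on $P^{\perp}\cX$ tends to $0$ as $T\rightarrow\infty$.
\item There is a centre-unstable manifold. That is, there is a $C^{6}$ map $\theta$ from a neighbourhood of $0\in K$ to $P^{\perp}\cX$, with $\theta(0)=0$ and $D\theta(0)=0$, such that $\iota(x)=x+\theta(x)$ satisfies
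\begin{equation}\label{inv}
\cV(\iota(x))=D\iota(x)V(x),\qquad\textrm{where } V(x):=P\cV(\iota(x)).
\end{equation}
\end{enumerate}
Thus $\iota$ maps orbits of the vector field $V$ to solutions of (\ref{flow}). We write $\psi_{t}$ for the flow of $V$.

\section{A criterion for generic instability}\label{sec:3}
\begin{theorem}\label{ThmC}
The Einstein metric $g$ is generically unstable in each of the following cases:
\begin{enumerate}[(i)]
\item $g$ is linearly unstable;
\item $g$ is neutral, $\Delta_{K}C=0$, and the Hessian $D^{2}C(x)$ is non-zero for every $x\in K\setminus\{0\}$;
\item $g$ is neutral, $C=0$, and the quadratic form $\Delta_{K}Q$ is positive definite.
\end{enumerate}
\end{theorem}

We first show that almost every orbit of $V$ leaves a fixed ball. We then transfer this to (\ref{flow}), and finally to the initial time of an arbitrary flow in the basin.

\subsection{The reduced flow}
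Put $\Phi=4F\circ\iota$ and $\Lambda=\mathrm{sgn}(\Phi)|\Phi|^{1-\sigma}$.

\begin{lemma}\label{redlem}
The following hold near $0\in K$.
\begin{enumerate}
\item $\Phi$ is strictly increasing along non-constant orbits of $V$, and an orbit segment from $x$ to $x'$ has length at most $A(\Lambda(x')-\Lambda(x))$.
\item If $g$ is neutral, then $V=4\nabla C+O(|x|^{3})$.
\item If $g$ is neutral and $C=0$, then $Q$ is a quartic form and $V=4\nabla Q+O(|x|^{4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Lemma \ref{gradlem}, (\ref{LS}) and (\ref{inv}) give
\begin{equation}\label{redgrad}
\nabla\Phi=V+O(|x||V|),\qquad |\Phi|^{\sigma}\leq A|V|.
\end{equation}
Along an orbit we therefore have $\dot{\Phi}\geq\frac{1}{2}|V|^{2}$, and $\dot{\Lambda}\geq|V|/A$ wherever $\Phi\neq0$. This proves (1).

If $g$ is neutral, then $F_{2}(\iota(x))=F_{2}(\theta(x))=O(|x|^{4})$. So $\Phi=4C+O(|x|^{4})$, and (2) follows from (\ref{redgrad}).

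If also $C=0$, then $V=O(|x|^{3})$, and so $DF(\iota(x))=O(|x|^{3})$ by (\ref{grad}) and (\ref{inv}). Let $\theta_{2}$ be the quadratic term of $\theta$. The vanishing of the quadratic term of $DF(\iota(x))$ says that $DF_{2}(\theta_{2}(x))+DF_{3}(x)=0$. The function of $k$ in (\ref{Qdef}) is concave, so it attains its supremum at the critical point $k=\theta_{2}(x)$. Hence $Q$ is a quartic form and $\Phi=4Q+O(|x|^{5})$. Now (3) follows from (\ref{redgrad}).
\end{proof}

As $V$ is $C^{6}$, these are Taylor expansions and may be differentiated. Let $\cT_{\rho}$ be the compact set of points whose forward orbit under $V$ stays in the closed ball $B_{\rho}\subset K$ of radius $\rho$ about $0$.

\begin{proposition}\label{null}
In each case of Theorem \ref{ThmC}, the set $\cT_{\rho}$ has Lebesgue measure zero for all small $\rho$.
\end{proposition}
\begin{proof}
In case (i) we have $\dv V(0)=-\tr (L|_{K})>0$, and in case (iii) we have $\dv V=4\Delta_{K}Q+O(|x|^{3})$. In both cases $\dv V>0$ on $B_{\rho}\setminus\{0\}$, so $\psi_{1}$ has Jacobian greater than $1$ on $\cT_{\rho}\setminus\{0\}$. Since $\psi_{1}(\cT_{\rho})\subset\cT_{\rho}$, the set $\cT_{\rho}$ is null.

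In case (ii) the divergence need not have a sign, and we only know that
\begin{equation}\label{divbound}
|V(x)|+|\dv V(x)|\leq A_{0}|x|^{2},\qquad DV(x)=S(x)+O(|x|^{2}),
\end{equation}
where $A_{0}$ is a constant and $S(x)=4D^{2}C(x)$. The idea is that an orbit can lose much volume only by lingering near some non-zero point, and that very few orbits do so.

Let $d=\dim K$. The symmetric matrix $S(x)$ is linear in $x$, trace-free, and non-zero for $x\neq0$. By compactness there is $\kappa>0$ such that its largest eigenvalue is at least $2(d+1)\kappa|x|$. Fix $\delta\in(0,1/10)$ such that
\begin{equation}\label{frozen}
|DV(y)-S(z)|\leq\tfrac{1}{2}\kappa|z|\qquad\textrm{if } |z|\leq\delta \textrm{ and } |y-z|\leq5\delta|z|.
\end{equation}

\emph{Step 1. Let $0<|z|\leq\delta$ and $s>0$. The set of points whose orbit stays within $5\delta|z|$ of $z$ for $0\leq t\leq s/|z|$ has measure at most $A|z|^{d}e^{-\kappa s}$.}

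One of the $d+1$ intervals $(2j\kappa|z|,2(j+1)\kappa|z|)$, $0\leq j\leq d$, contains no eigenvalue of $S(z)$. Call it $(a,a+2\kappa|z|)$, and split $K=K_{+}\oplus K_{-}$ into the eigenspaces above and below it. Then $a\geq 0$ and $K_{+}\neq0$. Let $v=v_{+}+v_{-}$ be the difference of two orbits of the kind considered, and put $q=|v_{+}|^{2}-|v_{-}|^{2}$. By (\ref{frozen}), whenever $q\geq0$ we have
$$\tfrac{1}{2}\dot{q}\geq(a+2\kappa|z|)|v_{+}|^{2}-a|v_{-}|^{2}-\tfrac{1}{2}\kappa|z||v|^{2}\geq\kappa|z|q.$$
If $v(0)\in K_{+}$, it follows that $|v(t)|\geq e^{\kappa|z|t}|v(0)|$. As $|v|\leq|z|$, we get $|v(0)|\leq|z|e^{-\kappa s}$. So the set meets each translate of $K_{+}$ in a set of diameter at most $|z|e^{-\kappa s}$, and Fubini's theorem gives the claim.

\emph{Step 2. The measure of the set of lingering points.}

For $y\in\cT_{\rho}\setminus\{0\}$, let $N(y)\leq\infty$ be the least positive integer $N$ with $|\psi_{N}(y)-y|\geq\delta|y|$. Put
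$$W_{s}=\{y\in\cT_{\rho}\setminus\{0\}:|y|N(y)\geq s\}.$$
Assume that $\rho\leq\delta$ and $4A_{0}\rho\leq\delta$. By (\ref{divbound}), the orbit of $y$ then stays within $2\delta|y|$ of $y$ for $0\leq t\leq N(y)$. So if $y\in W_{s}$ and $|y-z|\leq\delta|z|$, the orbit of $y$ stays within $5\delta|z|$ of $z$ for a time $s/(2|z|)$. Each shell $2^{-j-1}\rho\leq|y|\leq2^{-j}\rho$ is covered by a bounded number of balls $|y-z|\leq\delta|z|$ with centres in the shell. Summing the estimates of Step 1 gives
\begin{equation}\label{tail}
\Leb(W_{s})\leq Ae^{-\kappa s/2}.
\end{equation}
The zeros of $V$ in $B_{\rho}\setminus\{0\}$ lie in every $W_{s}$, and so form a null set.

\emph{Step 3. The remaining points.}

By Lemma \ref{redlem}, each point of $\cT_{\rho}$ at which $V\neq0$ lies in one of the countably many sets
$$Z=\{x\in\cT_{\rho}:\Phi(x)\leq a<\Phi(\psi_{1}(x))\},\qquad a\in\mathbb{Q}.$$
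It suffices to show that each such $Z$ is null. Since $\Phi$ is monotone, the sets $\psi_{l}(Z)$, $l=0,1,2,\dots$, are pairwise disjoint.

For $x\in Z$ define $n_{0}=0$, $x_{i}=\psi_{n_{i}}(x)$ and $n_{i+1}=n_{i}+N(x_{i})$, for as long as these times are finite. By Lemma \ref{redlem} the orbit of $x$ has length at most $\ell(\rho)$, where $\ell(\rho)\rightarrow0$ as $\rho\rightarrow0$. Suppose that $x_{0},\dots,x_{j-1}\notin W_{s}$. Then $\delta\sum_{i<j}|x_{i}|\leq\ell(\rho)$, so Liouville's formula and (\ref{divbound}) give, for $0\leq t\leq n_{j}$,
\begin{equation}\label{jac}
|\log\det D\psi_{t}(x)|\leq\sum_{i<j}4A_{0}|x_{i}|^{2}N(x_{i})\leq\frac{4A_{0}\ell(\rho)}{\delta}\,s\leq\frac{\kappa s}{4}.
\end{equation}
The last inequality holds once $\rho$ is small, independently of $s$.

Fix $s$, and let $Z_{\infty}$ be the set of $x\in Z$ for which no $x_{j}$ lies in $W_{s}$. By (\ref{jac}), the infinitely many disjoint sets $\psi_{l}(Z_{\infty})\subset B_{\rho}$ each have measure at least $e^{-\kappa s/4}\Leb(Z_{\infty})$. Hence $Z_{\infty}$ is null. Let $Z_{l}$ be the set of $x\in Z$ for which the first index $j$ with $x_{j}\in W_{s}$ has $n_{j}=l$. The sets $\psi_{l}(Z_{l})$ are disjoint subsets of $W_{s}$, so (\ref{tail}) and (\ref{jac}) give
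$$\Leb(Z)=\sum_{l\geq0}\Leb(Z_{l})\leq e^{\kappa s/4}\Leb(W_{s})\leq Ae^{-\kappa s/4}.$$
Letting $s\rightarrow\infty$ completes the proof.
\end{proof}

\subsection{Leaving a neighbourhood of the Einstein metric}
We now equip $\cX$ with the equivalent norm $\max(|Ph|,\|P^{\perp}h\|)$, still written $\|h\|$. The next proof uses the classical construction of an asymptotic phase.

\begin{proposition}\label{escape}
In each case of Theorem \ref{ThmC} there are $\eta,\epsilon_{0}>0$ with the following property. Let $U\subset K$ be non-empty and open, and let $\Gamma:U\rightarrow\cX$ satisfy
\begin{equation}\label{disc}
\|\Gamma(y)\|\leq\eta,\qquad\|\Gamma(y)-\Gamma(y')-(y-y')\|\leq\tfrac{1}{2}|y-y'|
\end{equation}
for all $y,y'\in U$. Then, for some $y\in U$, the solution of (\ref{flow}) starting at $\Gamma(y)$ reaches a point where $F>\epsilon_{0}$.
\end{proposition}
\begin{proof}
Choose $T$ so that $e^{-TL}$ has norm at most $1/8$ on $P^{\perp}\cX$, and let $\Psi$ be the time-$T$ map of (\ref{flow}). The matrix $DV(0)=-L|_{K}$ is symmetric and non-negative. After cutting off the non-linear part of $V$ outside a small ball, we may therefore assume that $\psi:=\psi_{T}$ is a diffeomorphism of $K$ whose inverse is $\frac{4}{3}$-Lipschitz.

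Fix $\rho_{0}$ such that $\cT_{\rho_{0}}$ is null and such that, on $B_{\rho_{0}}$, the field $V$ is unchanged, Lemma \ref{redlem} holds, and $\|D\theta\|\leq1$. Then fix $\rho$ so small that $\psi_{t}(B_{2\rho})\subset B_{\rho_{0}}$ for $0\leq t\leq T$, and that
$$\|D\Psi(h)-e^{-TL}\|\leq\tfrac{1}{8},\qquad \|\Psi(h)\|\leq\rho_{0}\qquad\textrm{for }\|h\|\leq\rho.$$

Let $\|h_{0}\|\leq\eta<\rho$, and put $h_{j}=\Psi^{j}(h_{0})$, $x_{j}=Ph_{j}$ and $d_{j}=\|h_{j}-\iota(x_{j})\|$. Suppose that $\|h_{j}\|\leq\rho$ for all $j<l$. Comparing $\Psi(h_{j})$ with $\Psi(\iota(x_{j}))=\iota(\psi(x_{j}))$ gives
$$|x_{j+1}-\psi(x_{j})|\leq\tfrac{1}{8}d_{j},\qquad\|P^{\perp}h_{j+1}-\theta(\psi(x_{j}))\|\leq\tfrac{1}{4}d_{j}.$$
Hence $d_{j+1}\leq\frac{3}{8}d_{j}$. For $0\leq j\leq l$ we obtain $d_{j}\leq2\eta(3/8)^{j}$ and
\begin{equation}\label{shadow}
|\psi^{j-l}(x_{l})-x_{j}|\leq\sum_{i=j}^{l-1}\left(\frac{4}{3}\right)^{i+1-j}\frac{d_{i}}{8}\leq\eta\left(\frac{3}{8}\right)^{j}.
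\end{equation}

Assume, for a contradiction, that $\|\Psi^{j}(\Gamma(y))\|\leq\rho$ for all $y\in U$ and all $j$. With $h_{0}=\Gamma(y)$, the points $\psi^{-l}(x_{l})$ and $\psi^{-l-1}(x_{l+1})$ differ by at most $2^{-l}\eta$. So they converge, uniformly in $y$, to a continuous function $\pi(y)$. By (\ref{shadow}),
\begin{equation}\label{phase}
|\psi^{j}(\pi(y))-x_{j}|\leq\eta(3/8)^{j}\qquad\textrm{for all } j,
\end{equation}
and in particular $\pi(y)\in\cT_{\rho_{0}}$.

We claim that $\pi$ is injective. Let $v_{j}=\Psi^{j}(\Gamma(y))-\Psi^{j}(\Gamma(y'))$ with $y\neq y'$. By (\ref{disc}) we have $Pv_{0}\neq0$ and $\|P^{\perp}v_{0}\|\leq|Pv_{0}|$. If $\|P^{\perp}v_{j}\|\leq|Pv_{j}|$, then
$$|Pv_{j+1}|\geq\tfrac{7}{8}|Pv_{j}|,\qquad\|P^{\perp}v_{j+1}\|\leq\tfrac{1}{4}|Pv_{j}|.$$
By induction $|Pv_{j}|\geq(7/8)^{j}|Pv_{0}|$, and then (\ref{phase}) shows that $\pi(y)\neq\pi(y')$. By invariance of domain, $\pi(U)$ is a non-empty open subset of $K$. It lies in the null set $\cT_{\rho_{0}}$, which is absurd.

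So for some $h_{0}=\Gamma(y)$ there is a first $l$ with $\|h_{l}\|>\rho$. Put $z=\psi^{-l}(x_{l})$. By (\ref{shadow}), $|z|\leq2\eta$ and the orbit segment from $z$ to $x_{l}$ lies in $B_{\rho_{0}}$. Also $|x_{l}|\geq\|h_{l}\|-d_{l}\geq\rho-2\eta$. Lemma \ref{redlem} now gives
$$\Lambda(x_{l})\geq\Lambda(z)+(\rho-4\eta)/A.$$
For all small $\eta$, this bounds $\Phi(x_{l})$ below by a positive constant independent of $\eta$ and $\Gamma$. Since $|4F(h_{l})-\Phi(x_{l})|\leq Ad_{l}\leq2A\eta$, the result follows on taking $\eta$ small.
\end{proof}

\subsection{The proof of Theorem \ref{ThmC}}
Let $\eta$ and $\epsilon_{0}$ be as in Proposition \ref{escape}. Let $\cO$ be the interior of the set of metrics whose Ricci flow reaches $\nu>\nu(g)+\epsilon_{0}$, and let $g_{0}\in\cB(g)$. We must show that $g_{0}\in\overline{\cO}$. The set $\cO$ is invariant under scaling and diffeomorphisms. We may therefore assume that, at some time $t_{0}$, the metric $g_{0}(t_{0})$ is so close to $g$ that
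\begin{equation}\label{close}
\|\Pi(g_{0}(t_{0}))\|<\eta,\qquad\|D\Pi(g_{0}(t_{0}))y-y\|\leq\tfrac{1}{4}|y|\quad\textrm{for } y\in K.
\end{equation}

For a small smooth tensor $k$, let $\gamma(k)$ be the solution at time $t_{0}$ of the Ricci--DeTurck flow with background $g_{0}(t)$ and initial value $g_{0}+k$. It is isometric to the Ricci flow of $g_{0}+k$ at time $t_{0}$, and it depends smoothly on $k$. The derivative $D\gamma(0)$ is the solution operator of the Lichnerowicz heat equation along $g_{0}(t)$.

This operator has dense range in $C^{\infty}$, by the usual duality argument. A distribution annihilating the range is the value at $t_{0}$ of a solution of the adjoint equation which is smooth for $t<t_{0}$ and vanishes at $t=0$. Backward uniqueness for linear parabolic equations \cite{LM} shows that this solution is zero.

We can thus choose a linear map $y\mapsto k_{y}$ from $K$ to the smooth symmetric tensors for which $y\mapsto D\gamma(0)k_{y}$ is as close as we wish, in $C^{r}$, to the inclusion of $K$. By (\ref{close}), the map $\Gamma(y)=\Pi(\gamma(k_{y}))$ then satisfies (\ref{disc}) on every sufficiently small open ball about $0$. Proposition \ref{escape} provides arbitrarily small $y$ for which the Ricci flow of $g_{0}+k_{y}$ reaches $\nu>\nu(g)+\epsilon_{0}$. It does so at a metric which, up to scaling and a diffeomorphism, lies in the neighbourhood of $g$ where $\nu$ is continuous. As the Ricci flow depends continuously on its initial value, $g_{0}+k_{y}\in\cO$. \qed

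\section{Higher variations of the entropy}\label{sec:4}
In this section $g$ is neutral, $n\geq4$, and $m=n-2$. For a metric $\gamma$, we write $\int_{\gamma}$ for integration against $dV_{\gamma}/\vol(g)$.

\subsection{A conformal formula}
Consider $\mathcal{W}(e^{2\varphi}\gamma,f,\frac{1}{2})$, and write its measure as $d\mu=e^{2\varphi-\chi}dV_{\gamma}/\vol(g)$. Then $f=\chi+m\varphi+\nu(g)+n/2$, and the constraint becomes
\begin{equation}\label{constraint}
\int_{\gamma}e^{2\varphi-\chi}=1.
\end{equation}
The scalar curvature of $e^{2\varphi}\gamma$ is
$$e^{-2\varphi}\left(\scal_{\gamma}-2(m+1)\Delta_{\gamma}\varphi-m(m+1)|\nabla\varphi|_{\gamma}^{2}\right).$$
After integrating by parts and using (\ref{constraint}), we find that $2(\mathcal{W}-\nu(g))$ equals
\begin{multline}\label{Sdef}
\cS(\gamma,\varphi,\chi)=-2+\int_{\gamma}\Big\{\scal_{\gamma}-n+2(1+\chi)+m\left(\Omega(\varphi)-|\nabla\varphi|_{\gamma}^{2}\right)\\
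+|\nabla\chi|_{\gamma}^{2}-2\langle\nabla\chi,\nabla\varphi\rangle_{\gamma}+2\chi(e^{2\varphi}-1)\Big\}e^{-\chi},
\end{multline}
where
$$\Omega(\varphi)=1+(2\varphi-1)e^{2\varphi}=2\varphi^{2}+\tfrac{8}{3}\varphi^{3}+2\varphi^{4}+O(\varphi^{5}).$$
Changing $\tau$ is equivalent to scaling the metric. So $2(\nu(e^{2\varphi}\gamma)-\nu(g))$ is the minimum of $\cS(\gamma,\varphi+c,\chi)$ over the constants $c$ and functions $\chi$ for which $(\varphi+c,\chi)$ satisfies (\ref{constraint}).

We apply this to smooth curves
$$\gamma_{s}=g+sk+O(s^{2}),\qquad\varphi_{s}=su+O(s^{2}),\qquad\textrm{with } k\in\varepsilon(g),\ u\in E.$$
The velocity of $e^{2\varphi_{s}}\gamma_{s}$ projects to $h_{u}+k\in K$. The minimiser depends smoothly on $s$, say $c=sc_{1}+O(s^{2})$ and $\chi=s\chi_{1}+O(s^{2})$.

\begin{lemma}\label{firstorder}
For such a curve, $c_{1}=0$ and $\chi_{1}=0$.
\end{lemma}
\begin{proof}
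We have $\scal_{\gamma_{s}}-n=O(s^{2})$. The functional $\gamma\mapsto\int_{\gamma}(\scal_{\gamma}-n+2)$ is critical at $g$, and its second variation in the direction $k$ is $-\frac{1}{2}(Lk,k)=0$. The constraint gives $\int\chi_{1}=2c_{1}$. Using $\Delta u=-2u$, the coefficient of $s^{2}$ in $\cS$ is therefore
$$2nc_{1}^{2}+\int\left(|\nabla\chi_{1}|^{2}-(\chi_{1}-2c_{1})^{2}\right).$$
It vanishes by Lemma \ref{curvelem}. As the non-zero eigenvalues of $-\Delta$ are at least $2$, the result follows.
\end{proof}

Since $\int u=0$ and $\int(4bu-2\langle\nabla b,\nabla u\rangle)=0$ for every function $b$, the terms of order $s^{j}$ in $c$ and $\chi$, for $j\geq 2$, do not contribute to the coefficient of $s^{j+1}$ in $\cS$.

\subsection{The cubic form}
The first and last terms in the following formula are known from \cite{Kr1} and \cite{BHMW} respectively. We need the mixed terms, and in particular the absence of a term linear in $u$ and quadratic in $k$.

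\begin{lemma}\label{cubic}
For $u\in E$ and $k\in\varepsilon(g)$,
$$C(h_{u}+k)=\frac{4m}{3}\int u^{3}+\frac{m}{2}\int k(\nabla u,\nabla u)+C(k),$$
and $12\,C(k)$ is the third derivative at $s=0$ of $\int\scal_{\gamma_{s}}$, where $\gamma_{s}=g\exp(sk)$.
\end{lemma}
\begin{proof}
Take this $\gamma_{s}$ and $\varphi_{s}=su$. Then $dV_{\gamma_{s}}=dV_{g}$ and
$$|\nabla u|^{2}_{\gamma_{s}}=|\nabla u|^{2}-s\,k(\nabla u,\nabla u)+O(s^{2}).$$
By Lemma \ref{firstorder} and the remark after it, the coefficient of $s^{3}$ in (\ref{Sdef}) can be read off with $c=0$ and $\chi=0$. By Lemma \ref{curvelem} this coefficient is $2C(h_{u}+k)$.
\end{proof}

\subsection{The quartic form}
We bound $Q$ from below using a curve of metrics conformal to graphs over $M$.

\begin{proposition}\label{quartic}
If $C=0$, then every $u\in E$ satisfies
$$2Q(h_{u})\geq\frac{4m(m+6)}{m+2}\left(\int u^{2}\right)^{2}+m(m-12)\left[3\left(\int u^{2}\right)^{2}-\int u^{4}\right].$$
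\end{proposition}
\begin{proof}
Put $v=u^{2}$, $w=|\nabla u|^{2}$ and $\epsilon=ms^{2}$, and take
$$\gamma_{s}=g+\epsilon\,du\otimes du,\qquad\varphi_{s}=su+s^{2}v.$$
Let $I$ be the coefficient of $s^{4}$ in the minimum of $\cS$. By Lemma \ref{curvelem}, $2Q(h_{u})\geq I$.

Let $Y$ be the operator $2+\frac{1}{2}\Delta$. The equation $\Delta u=-2u$ and Bochner's formula give
$$w=Yv,\qquad|\nabla^{2}u|^{2}=(Y-1)Yv.$$
The metric $\gamma_{s}$ is induced on the graph of $\sqrt{\epsilon}\,u$ in $M\times\mathbb{R}$. So $dV_{\gamma_{s}}=\sqrt{1+\epsilon w}\,dV_{g}$, and the Gauss equation gives
$$\scal_{\gamma_{s}}-n=\frac{\epsilon R}{1+\epsilon w}+\frac{\epsilon^{2}}{(1+\epsilon w)^{2}}\left(\tfrac{1}{2}|\nabla w|^{2}+\langle\nabla v,\nabla w\rangle\right),$$
where
$$R=(\Delta u)^{2}-|\nabla^{2}u|^{2}-2w=(4-Y-Y^{2})v.$$
As $\int(R+w)=0$, the quantity $-2+\int_{\gamma_{s}}(\scal_{\gamma_{s}}-n+2)$ is $O(\epsilon^{2})$. Using $-\Delta=4-2Y$, its coefficient of $\epsilon^{2}$ is
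$$\int\left(\tfrac{1}{2}|\nabla w|^{2}+\langle\nabla v,\nabla w\rangle-\tfrac{1}{2}wR-\tfrac{1}{4}w^{2}\right)=\left(v,(2Y+\tfrac{1}{4}Y^{2}-\tfrac{1}{2}Y^{3})v\right).$$

By Lemma \ref{firstorder}, the minimiser has $\varphi_{s}+c=su+s^{2}a+O(s^{3})$ and $\chi=s^{2}b+O(s^{3})$, where $a-v$ is constant. Expanding (\ref{Sdef}), we obtain
\begin{equation}\label{Iexp}
\begin{split}
I={}&m^{2}\left(v,(2Y+\tfrac{1}{4}Y^{2}-\tfrac{1}{2}Y^{3})v\right)\\
&+m\int\left\{2a^{2}-|\nabla a|^{2}+8av+2v^{2}+mw^{2}+\left(\tfrac{m}{2}w-b\right)(2v-w)\right\}\\
&+\int\left\{|\nabla b|^{2}-b^{2}-2\langle\nabla a,\nabla b\rangle+4ab+4bv-mbR\right\}.
\end{split}
\end{equation}
Take an orthonormal basis of eigenfunctions of $Y$, beginning with the constant $1$. The eigenvalues satisfy $y_{0}=2$ and $y_{j}\leq1$ for $j\geq1$. Let $v_{j},a_{j},b_{j}$ be the coefficients of $v,a,b$. Then (\ref{Iexp}) splits as $I=\sum_{j}I_{j}$.

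For $j\geq1$ we have $a_{j}=v_{j}$. Writing $y=y_{j}$,
\begin{multline*}
I_{j}=\left[m^{2}\left(3y+\tfrac{3}{4}y^{2}-\tfrac{1}{2}y^{3}\right)+m(8+2y)\right]v_{j}^{2}\\
+\left[4y-m(6-2y-y^{2})\right]v_{j}b_{j}+(3-2y)b_{j}^{2}.
\end{multline*}
The minimum of this expression over $b_{j}$ is $v_{j}^{2}$ times
$$m(12-m)+m(m+2)(3y-2)+\frac{y^{2}\left\{m^{2}(17-16y+3y^{2})+8m(2-y)-16\right\}}{4(3-2y)}.$$
For $y\leq1$ the quantity in braces is at least $4m^{2}+8m-16$, which is positive as $m\geq2$. Hence
\begin{equation}\label{Ij}
I_{j}\geq\left[m(12-m)+m(m+2)(3y_{j}-2)\right]v_{j}^{2}\qquad(j\geq1).
\end{equation}

For $j=0$, put $t=a_{0}+v_{0}$. At order $s^{2}$ the constraint (\ref{constraint}) reads $b_{0}=2t+mv_{0}$. Substituting this in (\ref{Iexp}) gives
\begin{equation}\label{I0}
I_{0}=(6m^{2}-4m)v_{0}^{2}+8mtv_{0}+2(m+2)t^{2}\geq\left(6m^{2}-4m-\frac{8m^{2}}{m+2}\right)v_{0}^{2}.
\end{equation}

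Finally, integrating $u^{3}\Delta u$ by parts shows that $3\int vw=2\int v^{2}$. Thus
$$\sum_{j\geq1}(3y_{j}-2)v_{j}^{2}=-4v_{0}^{2},\qquad\sum_{j\geq1}v_{j}^{2}=\int u^{4}-v_{0}^{2}.$$
Adding (\ref{Ij}) and (\ref{I0}) now yields
$$I\geq m(12-m)\left(\int u^{4}-3v_{0}^{2}\right)+\left(12m-\frac{8m^{2}}{m+2}\right)v_{0}^{2}.$$
As $v_{0}=\int u^{2}$, this is the stated bound.
\end{proof}

\section{Proofs of Theorems \ref{ThmH} and \ref{ThmS}}\label{sec:5}
\subsection{Irreducible kernels}
\begin{lemma}\label{irr}
Suppose that $g$ is neutral, that $K$ is a non-trivial irreducible representation of a group of isometries, and that $C\neq0$. Then $g$ is generically unstable.
\end{lemma}
\begin{proof}
The linear form $\Delta_{K}C$ is invariant, and hence zero. The set $\{x:D^{2}C(x)=0\}$ is a proper invariant subspace of $K$, and hence zero. So Theorem \ref{ThmC}(ii) applies.
\end{proof}

\begin{proposition}\label{hom}
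Let $(M^{n},g)$ be a compact homogeneous manifold with $\Ric(g)=g$, $n\geq4$ and $\varepsilon(g)=0$. Suppose that $E$ is an irreducible representation of the isometry group and that $\dim E\geq6$. Then $g$ is generically unstable.
\end{proposition}
\begin{proof}
As $E\neq0$, the metric is not linearly stable. By Theorem \ref{ThmC}(i) we may assume that it is neutral, so that $K\cong E$ by (\ref{kernel}). By Lemma \ref{irr} we may assume that $C=0$.

Let $u_{1},\dots,u_{d}$ be an orthonormal basis of $E$. The function $\sum u_{i}^{2}$ is invariant, and so equals $d$ everywhere. Let $u=\sum\xi_{i}u_{i}$, where the $\xi_{i}$ are independent standard Gaussian variables. The value of $u$ at each point is Gaussian with variance $d$, so
$$\mathbb{E}\int u^{4}=3d^{2},\qquad\mathbb{E}\left(\int u^{2}\right)^{2}=d(d+2).$$
Proposition \ref{quartic} and $d\geq6$ give
\begin{align*}
\mathbb{E}\,Q(h_{u})&\geq md\left(\frac{2(m+6)(d+2)}{m+2}+3(m-12)\right)\\
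&\geq md\left(\frac{64}{m+2}+3(m+2)-26\right)\geq md\,(16\sqrt{3}-26)>0.
\end{align*}
The map $u\mapsto h_{u}$ is a homothety, so $Q$ has positive mean for the standard Gaussian measure on $K$. By Gaussian integration by parts and Euler's identity, the mean of $\Delta_{K}Q$ is four times that of $Q$. But $\Delta_{K}Q$ is an invariant quadratic form on an irreducible representation, and so is a multiple of $|x|^{2}$. The multiple is therefore positive, and Theorem \ref{ThmC}(iii) applies.
\end{proof}

\subsection{Grassmannians of higher rank}
\begin{proposition}\label{Gr}
If $p,q\geq2$, then $Gr_{p}(\mathbb{C}^{p+q})$ is generically unstable.
\end{proposition}
\begin{proof}
The metric is neutral by Theorem \ref{CaoHe}. By the theorems of Matsushima and Koiso, $E$ and $\varepsilon(g)$ are both isomorphic to the adjoint representation of $SU(p+q)$. So $K$ carries no non-zero invariant linear form, and $\Delta_{K}C=0$. We first show that the invariant trilinear form
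$$\beta(k,u,u')=\int k(\nabla u,\nabla u'),\qquad k\in\varepsilon(g),\quad u,u'\in E,$$
is not zero. For this we write the deformations in matrix form (compare \cite{SS}).

The tangent space at a $p$-plane $S$ is $\mathrm{Hom}(S,S^{\perp})$. The scale of the metric does not affect whether $\beta$ vanishes, so we compute with $\langle X,X'\rangle=\mathrm{Re}\tr(X^{\ast}X')$. Let $B$ be a trace-free Hermitian matrix. Denote its blocks by $a\in\mathrm{End}(S)$, $b\in\mathrm{End}(S^{\perp})$ and $z\in\mathrm{Hom}(S,S^{\perp})$, and let $a^{\circ}$, $b^{\circ}$ be the trace-free parts of $a$, $b$. Differentiating along geodesics gives
$$\nabla_{X}a=z^{\ast}X+X^{\ast}z,\qquad\nabla_{X}b=-zX^{\ast}-Xz^{\ast}.$$
In particular $u_{B}:=\tr a$ has gradient $2z$. Consider the trace-free symmetric tensors
$$k_{1}(X,X')=\langle Xa^{\circ},X'\rangle,\qquad k_{2}(X,X')=\langle b^{\circ}X,X'\rangle.$$
A real orthonormal basis $e_{i}$ of the tangent space satisfies $\sum e_{i}e_{i}^{\ast}=2p\,\mathrm{Id}$, $\sum e_{i}^{\ast}e_{i}=2q\,\mathrm{Id}$ and $\sum e_{i}z^{\ast}e_{i}=0$. Hence
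$$\dv k_{1}=\left(2p-\frac{2}{p}\right)\langle z,\cdot\rangle,\qquad\dv k_{2}=-\left(2q-\frac{2}{q}\right)\langle z,\cdot\rangle,$$
and
$$k_{B}:=\frac{p}{p^{2}-1}k_{1}+\frac{q}{q^{2}-1}k_{2}$$
is divergence-free. The maps $B\mapsto u_{B}$ and $B\mapsto k_{B}$ are equivariant. On a symmetric space the non-negative Lichnerowicz Laplacian is the Casimir operator, which acts on the adjoint representation as twice the Einstein constant \cite{Koi}. So $u_{B}\in E$ and $k_{B}\in\varepsilon(g)$.

Now take $B=\zeta\zeta^{\ast}-\mathrm{Id}/(p+q)$ for a unit vector $\zeta$. Write $\zeta=\zeta_{1}+\zeta_{2}$ with $\zeta_{1}\in S$ and $\zeta_{2}\in S^{\perp}$. Then $z=\zeta_{2}\zeta_{1}^{\ast}$ and
$$k_{B}(z,z)=|\zeta_{1}|^{2}|\zeta_{2}|^{2}\left(\frac{|\zeta_{1}|^{2}}{p+1}+\frac{|\zeta_{2}|^{2}}{q+1}\right).$$
This is positive almost everywhere, so $\beta(k_{B},u_{B},u_{B})>0$.

Suppose that $D^{2}C(x)=0$ for some $x=h_{u}+k$. By Lemma \ref{cubic},
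$$0=D^{2}C(x)(h_{u'},k')=m\,\beta(k',u,u')\qquad\textrm{for all } u'\in E,\ k'\in\varepsilon(g).$$
The functions $u$ with this property form a proper invariant subspace of $E$, so $u=0$. Then
$$0=D^{2}C(x)(h_{u'},h_{u''})=m\,\beta(k,u',u'')\qquad\textrm{for all } u',u''\in E,$$
and the irreducibility of $\varepsilon(g)$ gives $k=0$ in the same way. So Theorem \ref{ThmC}(ii) applies.
\end{proof}

\subsection{The main theorems}
\begin{proof}[Proof of Theorem \ref{ThmH}]
If $M$ is reducible then it is linearly unstable, and Theorem \ref{ThmC}(i) applies. The Grassmannians of rank at least two are covered by Proposition \ref{Gr}. For every other irreducible $M$ we have $\varepsilon(g)=0$ by Theorem \ref{Koiso}, and $E$ is the adjoint representation of the simple Lie algebra $\mathfrak{g}$. As $M\neq\mathbb{CP}^{1}$, we have $n\geq4$ and $\dim\mathfrak{g}\geq8$. So Proposition \ref{hom} applies.
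\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmS}]
The listed spaces are linearly stable by Theorem \ref{CaoHe}, and for them the assertion is known \cite{Kr2}. (In our notation $K=0$, so $g$ is a strict local maximum and an isolated critical point of $\nu$ on the slice.)

Products and the other linearly unstable spaces are covered by Theorem \ref{ThmC}(i), and the neutral Hermitian spaces by Theorem \ref{ThmH}. By Theorem \ref{CaoHe}, only $G_{2}$ and $SU(N)/SO(N)$, $N\geq3$, remain.

For $G_{2}$ we have $\varepsilon(g)=0$, and $E$ is the first eigenspace of the Laplacian. By the Peter--Weyl theorem, $E$ is the irreducible representation $\mathbb{R}^{7}\otimes\mathbb{R}^{7}$ of $G_{2}\times G_{2}$. So Proposition \ref{hom} applies.

For $SU(N)/SO(N)$ we have $E=0$ by \cite[Theorem 4.3]{CH}, so $K=\varepsilon(g)\cong\mathfrak{su}(N)$. By Lemma \ref{cubic}, $C$ is a non-zero multiple of the third variation of the total scalar curvature on $\varepsilon(g)$, that is, of Koiso's obstruction polynomial (see \cite[Section 1]{SS}). This polynomial does not vanish identically, by \cite[Theorem 1.1]{HSS}. So Lemma \ref{irr} applies.
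\end{proof}

The argument also reaches coadjoint orbits that are not symmetric.

\begin{cor}
Let $M\neq\mathbb{CP}^{1}$ be a coadjoint orbit of positive dimension of a compact semisimple Lie group, with its K\"ahler--Einstein metric $g$. If $h^{1,1}(M)>1$ or $\varepsilon(g)=0$, then $g$ is generically unstable.
\end{cor}
\begin{proof}
If $h^{1,1}(M)>1$ then $g$ is linearly unstable. Otherwise $M$ is not a product, so its algebra $\mathfrak{g}$ of Killing fields is simple, and Proposition \ref{hom} applies with $E\cong\mathfrak{g}$.
\end{proof}

We do not know whether the condition on $\varepsilon(g)$ can be dropped here, or whether the conclusion holds for inhomogeneous K\"ahler--Einstein metrics that admit a non-zero Killing field.

\end{document}
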